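\documentclass[oneside,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}
\usepackage[textwidth=17cm,top=2cm,bottom=2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{set}[thm]{Settings}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
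\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Splitting and decomposition of $K$-trivial varieties]{A splitting theorem for $K$-trivial varieties and their decomposition into primitive factors in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety in characteristic $p>0$ which is not uniruled and has numerically trivial canonical divisor.
We prove that every dominant rational map from $X$ to a non-uniruled variety comes from a product structure on a finite cover of $X$.
This extends a theorem of Koll\'ar and Larsen to positive characteristic.
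As an application, we obtain a decomposition of Beauville--Bogomolov type: a finite \'etale cover of $X$ is universally homeomorphic to a product of an abelian variety and primitive $K$-trivial varieties.
We assume neither ordinarity nor a lower bound on $p$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The Beauville--Bogomolov decomposition (\cite{Bog74,Bea83}) describes a complex projective manifold $X$ with $K_X\equiv 0$.
After a finite \'etale cover, $X$ is the product of an abelian variety with simply connected Calabi--Yau and hyperk\"ahler manifolds.
The factors are found through the holonomy of a Ricci-flat metric.
Koll\'ar and Larsen showed that they can also be recognized by birational geometry alone.

\begin{thm}[{\cite[Theorem 3]{KL09}}]\label{thm: KL}
Let $X$ be a simply connected complex projective manifold with $K_X\equiv 0$, and let $f:X\dashrightarrow Y$ be a dominant map to a variety that is not uniruled.
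Then $X\cong W\times Z$, and $f$ is the projection to $Z$ followed by a generically finite map $Z\dashrightarrow Y$.
\end{thm}

This gives a notion of an irreducible factor that makes sense in every characteristic.

\begin{defn}\label{defn: primitive}
Let $V$ be a normal projective non-uniruled variety of positive dimension such that $K_V$ is $\bbQ$-Cartier and numerically trivial.
We call $V$ \textbf{primitive} if no finite quasi-\'etale cover of $V$ has a dominant rational map to a non-uniruled variety $Y$ with $0<\dim Y<\dim V$.
\end{defn}

By the two results above, the simply connected primitive manifolds over $\bbC$ are exactly the Calabi--Yau and hyperk\"ahler factors of the decomposition.

The search for a decomposition in characteristic $p>0$ was taken up by Patakfalvi and Zdanowicz.
Since there is no algebraic substitute for the metric, they treat the weak form of the problem, which concerns only the abelian factor.
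They solve it for weakly ordinary varieties in \cite[Theorem 1.1]{PZ26}, and they ask in \cite[Remark 1.4]{PZ26} how this hypothesis can be relaxed.
The Albanese morphism was studied further in \cite{EP23,Eji23,Zha26}, and Fan and Zhang recently removed the ordinarity.

\begin{thm}[{\cite[Theorem 1.1 \& Corollary 1.3]{FZ26}}]\label{thm: FZ}
Let $X$ be a smooth projective variety with $K_X\equiv 0$ over an algebraically closed field of characteristic $p>0$.
Then the Albanese morphism $X\rightarrow A$ is a fibration, and $X\times_AA'\cong X_0\times A'$ over $A'$ for some isogeny $A'\rightarrow A$, where $X_0$ is the fibre over the origin.
\end{thm}

These decompositions split off an abelian variety and leave the remaining factor untouched.
In particular, they are empty for simply connected varieties.
To our knowledge, the following has remained open even in the weakly ordinary case.

\begin{que}\label{que: main}
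Does Theorem \ref{thm: KL} have an analogue in characteristic $p>0$?
Is a variety with numerically trivial canonical divisor built from primitive ones?
\end{que}

We answer both questions for all smooth projective varieties that are not uniruled.
Over $\bbC$, this condition follows from $K_X\equiv 0$.
In characteristic $p$, it holds for weakly ordinary varieties with $K_X\sim 0$ by \cite{PZ21}, and also for many non-ordinary ones, such as all abelian varieties and all K3 surfaces of finite height.

\subsection{The splitting theorem}
We work over an algebraically closed field $k$ of characteristic $p>0$.
Our main result is proved in Section \ref{section: splitting}.

\begin{thm}[cf. Theorem \ref{thm: splitting in text}]\label{thm: splitting}
Let $X$ be a smooth projective non-uniruled variety with $K_X\equiv 0$, and let $f:X\dashrightarrow Y$ be a dominant map to a non-uniruled variety.
Then there is a commutative diagram
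\[\begin{tikzcd}
W\times Z \arrow[r,"\rho"] \arrow[d,"\mathrm{pr}_2"'] & X' \arrow[r,"\tau"] & X \arrow[d,dashed,"f"] \\
Z \arrow[rr,dashed] && Y
\end{tikzcd}\]
such that
\begin{enumerate}
\item $\tau$ is a finite \'etale cover and $\rho$ is a finite universal homeomorphism,
\item $W$ and $Z$ are normal projective varieties with numerically trivial $\bbQ$-Cartier canonical divisors,
\item $Z\dashrightarrow Y$ is dominant and generically finite.
\end{enumerate}
\end{thm}

The general plan of the proof is that of \cite{CH19,PZ26,Eji23,Zha26}.
One shows that the direct images of a polarization have no positivity in either direction, and concludes that the family is constant.
For the last step we use Tannakian duality, as Yang Zhang does for numerically flat bundles in \cite[Theorem 1.5]{Zha26}.
The isotriviality theorem \cite[Theorem 1.6]{Zha26} itself does not apply here.
It needs a morphism onto a smooth projective base with strongly $F$-regular geometric generic fibre.
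We have only a rational map, no resolution of the base, and no control of the $F$-singularities of the geometric fibres.

We therefore take $X$ itself as the base, and study the projection $X\times_YX\rightarrow X$ outside a set of codimension two.
Its generic fibre is regular.
As in the work of Ejiri and Patakfalvi \cite{EP23}, this suffices to apply the trace of the absolute Frobenius, at the cost of a Frobenius pushforward on the base.
That pushforward does no harm to slopes, because $\Omega_X$ is strongly semistable of degree zero.
This semistability is due to Langer when $p\geq(\dim X-1)(\dim X-2)$ (\cite[Corollary 3.3]{Lan15}), and \cite[Remark 1.7]{BPZ26} removes the bound assuming resolution of singularities.
Proposition \ref{prop: semistability} gives a proof that needs neither assumption.
It follows that the direct images are semistable, and this is enough to make $f$ an associated bundle in codimension one.
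The structure group is finite since the fibre is not uniruled.
Finally, a computation of section rings extends the product structure over the missing locus.

\subsection{Decomposition into primitive factors}
In Section \ref{section: decomposition}, we iterate the splitting theorem.
We write $\widehat q(V)=0$ if no finite \'etale cover of $V$ has a non-constant morphism to an abelian variety.

\begin{thm}[cf. Theorem \ref{thm: decomposition in text} \& Theorem \ref{thm: images in text}]\label{thm: decomposition}
Let $X$ be a smooth projective non-uniruled variety with $K_X\equiv 0$.
Then there are a finite \'etale cover $X'\rightarrow X$, with Albanese morphism $X'\rightarrow A$, and fibrations $X'\rightarrow X_i$ for $1\leq i\leq r$, such that
\begin{enumerate}
\item the map $X'\rightarrow A\times X_1\times\cdots\times X_r$ is a finite universal homeomorphism,
\item each $X_i$ is a $\bbQ$-factorial primitive variety with $\widehat q(X_i)=0$,
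\item for every dominant map $X'\dashrightarrow Y$ to a non-uniruled variety, there are an abelian subvariety $A_0\subset A$ and a subset $J\subset\{1,\dots,r\}$ such that $k(Y)$ and $k(A/A_0\times\prod_{i\in J}X_i)$ have the same algebraic closure in $k(X')$.
\end{enumerate}
In particular, the subfields $k(X_i)$ of $k(X')$ are unique up to order.
\end{thm}

\begin{rmk}
Inseparable maps and singular factors already have to be allowed in the weak decomposition, see \cite[Remark 1.2]{PZ26}.
The hypothesis that $X$ is not uniruled cannot be dropped either, as Theorem \ref{thm: splitting} fails for the Albanese morphism of a quasi-hyperelliptic surface.
Our factors are irreducible in the sense of Definition \ref{defn: primitive}.
We do not determine their fundamental groups or their differential forms, so we do not sort them into a Calabi--Yau type and a symplectic type.
\end{rmk}

\subsection{Wild fibrations over a $K$-trivial base}
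The slope argument in Section \ref{section: associated bundles} only needs $-K_X$ to be nef.
It gives the following statement, in which the fibres may be arbitrarily singular or non-reduced.
When $Y$ is an abelian variety, the stronger result \cite[Theorem 1.2]{FZ26} holds over all of $Y$.

\begin{thm}[cf. Corollary \ref{cor: wild in text}]\label{thm: wild}
Let $f:X\rightarrow Y$ be a surjective morphism of smooth projective varieties.
Assume that $-K_X$ is nef, that $K_Y\equiv 0$, and that $Y$ is not uniruled.
Then, away from a closed subset of codimension at least two in $Y$, the morphism $f$ is the bundle associated to a torsor under an affine group scheme of finite type.
\end{thm}

\subsection*{Notations and conventions}
Varieties are integral, and so are their covers.
An open subset is \textbf{big} if its complement has codimension at least two.
A finite morphism of normal varieties is \textbf{quasi-\'etale} if it is \'etale over a big open subset.
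A \textbf{fibration} is a projective morphism $f$ with $f_*\calO=\calO$.
Uniruledness is not required to be separable, and a point is not uniruled.
Torsors are taken in the fppf topology.
If $P\rightarrow V$ is a $G$-torsor and $G$ acts on $W$, the \textbf{associated bundle} is $(P\times W)/G\rightarrow V$.
The letter $F$ denotes the absolute Frobenius, and $V^{(q)}$ denotes the Frobenius twist of $V$ for a power $q$ of $p$.
We write $\calL^m$ for the tensor powers of a line bundle.

\section{Preliminaries}\label{section: preliminaries}
\subsection{Uniruledness}
We use the following standard facts without comment, see \cite[Section IV.1]{Kol96}.
Uniruledness passes to the image under a generically finite map.
It is invariant under purely inseparable maps and under extensions of the algebraically closed base field.
If the reduced geometric generic fibre of a dominant map is uniruled, then so is the total space.
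Finally, $V$ is uniruled if there is a dominant map $T\times\bbP^1\dashrightarrow V$ which is non-constant on the general $\bbP^1$.

Our source of rational curves is bend and break.

\begin{thm}[{\cite{MM86}, \cite[Theorem II.5.8]{Kol96}}]\label{thm: MM}
Let $V$ be a normal projective variety over an algebraically closed field.
Suppose that a family of morphisms from smooth projective curves $C_t$ to the smooth locus of $V$ covers a dense subset of $V$, and that $K_V\cdot C_t<0$.
Then $V$ is uniruled.
\end{thm}

We will combine it with a theorem of Tanaka.

\begin{thm}[{\cite[Theorem 1.1 \& Theorem 4.2]{Tan18}}]\label{thm: Tanaka}
Let $V$ be a regular projective variety over a field $l$ which is algebraically closed in $l(V)$.
Let $V'$ be the normalization of $(V_{\bar l})_{\mathrm{red}}$, with its map $\pi:V'\rightarrow V$.
If $V_{\bar l}$ is not normal, then $K_{V'}+C\sim\pi^*K_V$ for a non-zero effective Weil divisor $C$.
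\end{thm}

\subsection{Universal homeomorphisms}
A morphism of normal projective varieties is a universal homeomorphism if and only if it is finite, surjective and purely inseparable.
This holds if and only if it is bijective on closed points.
We write $V\approx V'$ when we are given an isomorphism of the perfections over $k$.
It is represented by a universal homeomorphism $V\rightarrow V'^{(q)}$ for $q\gg0$.

The relation $\approx$ is an equivalence relation compatible with products.
It identifies the underlying topological spaces and the finite \'etale covers (\cite[IX.4.10]{SGA1}).
It also preserves uniruledness and the existence of a non-constant morphism to an abelian variety.

\subsection{Slopes on a non-uniruled $K$-trivial variety}

\begin{set}\label{set: base}
Let $B$ be a smooth projective non-uniruled variety of positive dimension with $K_B\equiv 0$.
Degrees and slopes are taken with respect to an arbitrary ample divisor $H$.
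For a coherent sheaf on a big open subset of $B$, they are those of its reflexive extension to $B$.
\end{set}

A torsion-free sheaf is \textbf{strongly semistable} if all of its Frobenius pullbacks are slope semistable.
The next theorem holds on every smooth projective variety.

\begin{thm}[{\cite[Theorem 2.7 \& Theorem 6.1]{Lan04}, \cite{RR84}}]\label{thm: Langer}
For a torsion-free sheaf $\calE$, the Harder--Narasimhan factors of $F^{e*}\calE$ are strongly semistable when $e\gg0$.
The tensor product of two strongly semistable sheaves is strongly semistable modulo torsion.
\end{thm}

By a \textbf{foliation}, we mean a saturated subsheaf of $T_B$ which is closed under Lie brackets and $p$-th powers.

\begin{lem}\label{lem: foliation}
Every foliation $\calF\subset T_B$ has $\deg\calF\leq 0$.
\end{lem}
\begin{proof}
The quotient $\pi:B\rightarrow B/\calF$ is a finite purely inseparable map onto a normal projective variety.
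By \cite[Corollary 3.4]{Eke87}, we have $\pi^*K_{B/\calF}\sim K_B-(p-1)c_1(\calF)$.
A general complete intersection curve for a large multiple of $H$ maps into the smooth locus of $B/\calF$.
So if $\deg\calF>0$, then $B/\calF$ is uniruled by Theorem \ref{thm: MM}, and hence so is $B$.
\end{proof}

The use of the second fundamental form in the following proof goes back to \cite{MR83} and \cite{SB91}.
See \cite[Section 3]{JLR26} for a similar argument on globally $F$-split varieties.

\begin{prop}\label{prop: semistability}
Every semistable sheaf on $B$ is strongly semistable, and $T_B$ and $\Omega_B$ are semistable.
\end{prop}
\begin{proof}
Let $\calE$ be semistable, and take $e$ as in Theorem \ref{thm: Langer}.
It suffices to show that $F^{e*}\calE$ is semistable.
Suppose it is not.
Let $\calG$ be its maximal destabilizing subsheaf and $\calQ$ the quotient.
By Theorem \ref{thm: Langer}, we have $\mu_{\max}(\sHom(\calG,\calQ))<0$.

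Let $j\leq e$ be minimal such that $\calG$ is the pullback of a saturated subsheaf $\calG'\subset F^{j*}\calE$, and put $\calQ'=F^{j*}\calE/\calG'$.
Then $\mu_{\max}(\sHom(\calG',\calQ'))<0$ as well.
We have $j\geq1$ because $\calE$ is semistable.
By Cartier descent and the minimality of $j$, the canonical connection $\nabla$ on $F^*(F^{(j-1)*}\calE)$ does not preserve $\calG'$.
So the second fundamental form
\[
\beta:T_B\rightarrow\sHom(\calG',\calQ')
\]
is non-zero, and its image has negative degree.
As $\deg T_B=0$, we get $\deg\ker\beta>0$.
Now $\ker\beta$ is saturated and consists of the vector fields $D$ with $\nabla_D\calG'\subset\calG'$.
Since $\nabla$ is flat and has zero $p$-curvature, $\ker\beta$ is a foliation.
This contradicts Lemma \ref{lem: foliation}.

Next, suppose that $T_B$ is not semistable.
Its maximal destabilizing subsheaf $\calF$ has slope $\mu>0$, and is strongly semistable by the first part.
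Then $\calF\otimes\calF$ and $F^*\calF$ are semistable of slopes $2\mu$ and $p\mu$, and both slopes exceed $\mu_{\max}(T_B/\calF)$.
So the $\calO_B$-linear map $\calF\otimes\calF\rightarrow T_B/\calF$ given by the bracket vanishes.
The $p$-th power then gives an $\calO_B$-linear map $F^*\calF\rightarrow T_B/\calF$, which vanishes too.
Thus $\calF$ is a foliation of positive degree, again contradicting Lemma \ref{lem: foliation}.
\end{proof}

\begin{cor}\label{cor: slope rules}
Let $\calE$ and $\calE'$ be coherent sheaves of positive rank on a big open subset of $B$.
\begin{enumerate}
\item If there is a generically surjective map $\calE\rightarrow\calE'$, then $\mu_{\min}(\calE')\geq\mu_{\min}(\calE)$.
\item We have $\mu_{\min}(\calE\otimes\calE')=\mu_{\min}(\calE)+\mu_{\min}(\calE')$ and $\mu_{\min}(F^*\calE)=p\,\mu_{\min}(\calE)$.
\item We have $\mu_{\min}(F^e_*\calE)\geq p^{-e}\mu_{\min}(\calE)$ for all $e\geq0$.
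\end{enumerate}
\end{cor}
\begin{proof}
The first statement is standard.
The second follows by applying Proposition \ref{prop: semistability} and Theorem \ref{thm: Langer} to the Harder--Narasimhan factors.

For the third, we may assume that $\calE$ is locally free.
We have $F^{e*}F^e_*\calE=\mathrm{pr}_{1*}\mathrm{pr}_2^*\calE$ for the two projections of the fibre product of $F^e$ with itself.
The ideal of the diagonal in this fibre product is nilpotent.
Its powers give a finite filtration of $F^{e*}F^e_*\calE$ whose graded pieces are quotients of the sheaves $\Omega_B^{\otimes i}\otimes\calE$.
Since $\mu_{\min}(\Omega_B)=0$, we obtain
\[
p^e\mu_{\min}(F^e_*\calE)=\mu_{\min}(F^{e*}F^e_*\calE)\geq\mu_{\min}(\calE).\qedhere
\]
\end{proof}

\section{Associated bundles in codimension one}\label{section: associated bundles}
This section contains the isotriviality results, including Theorem \ref{thm: wild}.
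We keep Settings \ref{set: base}.
We fix a big open subset $B^\circ\subset B$, and write $\eta$ for its generic point.

\subsection{A criterion by semistability}
The following is a version of \cite[Theorem 1.5]{Zha26} in which numerical flatness is weakened to semistability.
The conclusion then holds only in codimension one.
Tannakian categories of slope-stable sheaves appear in \cite{BK08}.

\begin{thm}\label{thm: criterion}
Let $\calS=\bigoplus_{m\geq0}\calS_m$ be a commutative graded $\calO_{B^\circ}$-algebra with $\calS_0=\calO_{B^\circ}$.
Let $\lambda$ be the degree of a line bundle on $B$.
Assume that
\begin{enumerate}
\item each $\calS_m$ is a torsion-free semistable coherent sheaf of slope $m\lambda$, and
\item the stalk $\calS_\eta$ is generated in degree one.
\end{enumerate}
Then there is a graded $k$-algebra $S$ such that, for every point $b\in B^\circ$ of codimension at most one, the $\calO_{B,b}$-algebra $\calS_b$ is generated in degree one and
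\[
\calS\otimes\overline{k(b)}\cong S\otimes_k\overline{k(b)}
\]
as graded $\overline{k(b)}$-algebras.
\end{thm}
\begin{proof}
After twisting $\calS_m$ by the $m$-th power of a line bundle, we may assume $\lambda=0$.
Let $\calC$ be the category of semistable sheaves of slope zero on big open subsets of $B$, together with the zero sheaf.
A morphism in $\calC$ is a map of sheaves defined on some big open subset.

The image of a morphism in $\calC$ has degree at least zero, and its saturation has degree at most zero.
So both have degree zero, and they agree on a big open subset.
On a big open subset, the kernel, image and cokernel are therefore locally free and semistable of slope zero.
Hence $\calC$ is abelian, and $\calE\mapsto\calE\otimes\overline{k(b)}$ is exact for every point $b$ of codimension at most one.
By Corollary \ref{cor: slope rules}, the category $\calC$ is closed under tensor products.
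It is also closed under duals, and $\mathrm{End}(\calO_B)=k$.
Thus $\calC$ is Tannakian, and each such $b$ gives a fibre functor $\omega_b$ over $\overline{k(b)}$.

The multiplication $\calS_1^{\otimes m}\rightarrow\calS_m$ is generically surjective, so it is an epimorphism in $\calC$.
This shows that $\calS_b$ is generated in degree one.
It also shows that every $\calS_m$ lies in the Tannakian subcategory $\calC'$ generated by $\calS_1$.
A Tannakian category with a tensor generator has a fibre functor over a finite extension of the base field (\cite[Corollaire 6.20]{Del90}).
So $\calC'$ has a fibre functor $\omega$ over $k$, and we put $S=\bigoplus_m\omega(\calS_m)$.
By \cite[Proposition 2.20 \& Theorem 3.2]{DM82}, the tensor isomorphisms from $\omega\otimes_k\overline{k(b)}$ to $\omega_b$ form a torsor under a group scheme of finite type.
This torsor has a $\overline{k(b)}$-point, which gives the required isomorphism.
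\end{proof}

We pass from isomorphic fibres to an associated bundle by a standard argument with Hilbert schemes.

\begin{lem}\label{lem: Hilbert}
Let $\calA$ be a vector bundle of rank $d+1$ on a variety $V$, and let $\calX\subset\bbP(\calA)$ be a closed subscheme which is flat over $V$.
Let $W\subset\bbP^d_k$ be a closed subscheme with stabilizer group scheme $G\subset\PGL_{d+1}$.
Let $V^\circ\subset V$ be the set of points over which the geometric fibre of $\calX$ is projectively equivalent to $W$.
If $V^\circ$ contains the generic point, then it is open, and $\calX|_{V^\circ}\subset\bbP(\calA)|_{V^\circ}$ is obtained from $W\subset\bbP^d$ by twisting with a $G$-torsor $P\rightarrow V^\circ$.
\end{lem}
\begin{proof}
Let $Q\rightarrow V$ be the $\PGL_{d+1}$-torsor of trivializations of $\bbP(\calA)$.
The family $\calX$ defines an equivariant morphism $\gamma:Q\rightarrow\Hilb(\bbP^d)$.
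The orbit of $[W]$ is a locally closed subscheme isomorphic to $\PGL_{d+1}/G$.
Its preimage is a locally closed subscheme of the integral scheme $Q$ and contains the generic point, so it is an open subscheme.
As a set, it is the preimage of $V^\circ$.
Hence $V^\circ$ is open.
The equivariant map $Q|_{V^\circ}\rightarrow\PGL_{d+1}/G$ reduces the structure group to $G$, and $P=\gamma^{-1}([W])$ is the required torsor.
\end{proof}

\subsection{Semistability of direct images}
We now produce algebras to which Theorem \ref{thm: criterion} applies.
The morphism $g$ below need not be proper, and its generic fibre need not be geometrically regular.

\begin{set}\label{set: family}
Let $X$ be a smooth projective variety with $-K_X$ nef.
Let $R\subset B^\circ\times X$ be an integral Gorenstein locally closed subscheme, with projections $g:R\rightarrow B^\circ$ and $h:R\rightarrow X$.
We assume that
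\begin{enumerate}
\item the generic fibre $R_\eta$ is non-empty, regular, and closed in $X_{k(\eta)}$,
\item $\omega_R\cong g^*\calN\otimes h^*\omega_X$ for a line bundle $\calN$ of degree zero on $B$, and
\item $g_*h^*\calM$ is coherent for every line bundle $\calM$ on $X$.
\end{enumerate}
\end{set}

By Fujita vanishing (\cite{Fuj83}) and Castelnuovo--Mumford regularity, a large power $\calL$ of a very ample line bundle on $X$ has the following property.
For all $a\geq1$ and $j\geq0$, the maps
\begin{equation}\label{eq: surjections}
\begin{aligned}
H^0(X,\calL\otimes\omega_X^{-j})\otimes H^0(X,\calL)^{\otimes(a-1)}&\longrightarrow H^0(X,\calL^a\otimes\omega_X^{-j}),\\
H^0(X,\calL^a\otimes\omega_X^{-j})\otimes_kk(\eta)&\longrightarrow H^0(R_\eta,\calL^a\otimes\omega_X^{-j})
\end{aligned}
\end{equation}
are surjective.
We fix such an $\calL$, and put
\[
\calE_{a,j}=g_*h^*(\calL^a\otimes\omega_X^{-j}),\qquad\calE_a=\calE_{a,0},\qquad\ell_a=\mu_{\min}(\calE_a).
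\]
These sheaves are torsion-free because $R$ is integral.

\begin{lem}\label{lem: superadditive}
We have $\ell_{a+b}\geq\ell_a+\ell_b$ for $a,b\geq1$, and $\mu_{\min}(\calE_{a,j})\geq\ell_{a-1}$ for $a\geq2$ and $j\geq0$.
In particular, $\ell_a/a$ converges to $\lambda:=\sup_a\ell_a/a$, which may a priori be $+\infty$.
\end{lem}
\begin{proof}
By \eqref{eq: surjections}, the multiplication maps $\calE_a\otimes\calE_b\rightarrow\calE_{a+b}$ and $H^0(X,\calL\otimes\omega_X^{-j})\otimes_k\calE_{a-1}\rightarrow\calE_{a,j}$ are generically surjective.
The inequalities follow from Corollary \ref{cor: slope rules}, and the convergence from Fekete's lemma.
\end{proof}

Since $R$ is Gorenstein, Grothendieck duality gives trace maps $\Tr^e:F^e_*\omega_R^{1-p^e}\rightarrow\calO_R$, which are compatible with composition.
The map $\Tr^e$ generates $\sHom(F^e_*\omega_R^{1-p^e},\calO_R)$ as an $F^e_*\calO_R$-module.
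The next lemma is a standard use of Fujita vanishing, compare \cite[Proposition 3.1]{Eji23}.

\begin{lem}\label{lem: trace}
Let $m\geq0$ and $0\neq s\in H^0(R_\eta,\calL^m)$.
Then there are integers $e_0\geq1$ and $N_0>m$ with the following property.
Put $q_i=p^{ie_0}$ and $t_i=(q_i-1)/(q_1-1)$.
For all $N\geq N_0$ and $i\geq1$, the map
\[
H^0(R_\eta,\calL^{q_iN-mt_i}\otimes\omega_R^{1-q_i})\longrightarrow H^0(R_\eta,\calL^N),\qquad x\longmapsto\Tr^{ie_0}(s^{t_i}x)
\]
is surjective.
\end{lem}
\begin{proof}
As $R_\eta$ is regular and $F$-finite, the sheaf $F^e_*\calL^m$ is locally free on $R_\eta$.
Its section $s$ is part of a basis at a point $z$ exactly when $s\notin\mathfrak m_z^{[p^e]}\calL^m$.
For each $e$ this condition defines an open subset.
These subsets increase with $e$ and cover $R_\eta$, so one of them, say for $e=e_0$, is all of $R_\eta$.
Since the trace generates the module of homomorphisms, the map
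\[
\varphi:F^{e_0}_*(\calL^{-m}\otimes\omega_R^{1-q_1})\longrightarrow\calO_{R_\eta},\qquad x\longmapsto\Tr^{e_0}(sx)
\]
is surjective.
Let $\calK$ be its kernel.

Put $\calM_i=\calL^{q_iN-mt_i}\otimes\omega_R^{1-q_i}$ for $i\geq0$.
Then $\calM_0=\calL^N$ and $\calM_{i+1}=\calM_i^{q_1}\otimes\calL^{-m}\otimes\omega_R^{1-q_1}$.
Twisting $\varphi$ by $\calM_i$ gives exact sequences
\[
0\longrightarrow\calK\otimes\calM_i\longrightarrow F^{e_0}_*\calM_{i+1}\longrightarrow\calM_i\longrightarrow0
\]
on $R_\eta$.
The line bundle $\omega_R^{-1}$ is nef on $R_\eta$, and $q_iN-mt_i\geq N-m$ when $N\geq m$.
By Fujita vanishing, there is an $N_0>m$ such that $H^1(R_\eta,\calK\otimes\calM_i)=0$ for all $N\geq N_0$ and all $i$.
So all the maps $H^0(\calM_{i+1})\rightarrow H^0(\calM_i)$ are surjective.
The map in the statement is their composition.
\end{proof}

\begin{prop}\label{prop: direct images}
After replacing $\calL$ by a power, the algebra $\calO_{B^\circ}\oplus\bigoplus_{m\geq1}\calE_m$ satisfies the assumptions of Theorem \ref{thm: criterion}.
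\end{prop}
\begin{proof}
Let $m\geq0$, and let $\calG\subset\calE_m$ be a non-zero coherent subsheaf.
Choose $0\neq s\in\calG_\eta$, and apply Lemma \ref{lem: trace} to $s$.
Fix $N\geq N_0$, and write $e=ie_0$, $q=q_i$ and $t=t_i$.
We twist $\Tr^e$ by $h^*\calL^N$ and push it forward along $g$.
By Settings \ref{set: family}(2), this gives a map $F^e_*(\calN^{1-q}\otimes\calE_{qN,q-1})\rightarrow\calE_N$ on $B^\circ$.
Composing with multiplication, we get a map
\[
F^e_*\left(\calN^{1-q}\otimes\calG^{\otimes t}\otimes\calE_{qN-mt,\,q-1}\right)\longrightarrow\calE_N,
\]
which is generically surjective by Lemma \ref{lem: trace}.
Corollary \ref{cor: slope rules} and Lemma \ref{lem: superadditive} now give
\[
\ell_N\geq\frac1q\left(t\,\mu_{\min}(\calG)+\ell_{qN-mt-1}\right).
\]
As $i\rightarrow\infty$, the ratio $t/q$ tends to $\varepsilon:=1/(q_1-1)\in(0,1]$.
Hence
\begin{equation}\label{eq: key}
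\ell_N\geq\varepsilon\,\mu_{\min}(\calG)+(N-\varepsilon m)\lambda\qquad\text{for all }N\geq N_0.
\end{equation}

We first take $m=0$, $\calG=\calO_{B^\circ}$ and $s=1$.
Then \eqref{eq: key} reads $\ell_N\geq N\lambda$.
So $\lambda$ is finite, and $\ell_N=N\lambda$ for all $N\gg0$.
Next we take any $m\geq1$, and let $\calG$ be the maximal destabilizing subsheaf of $\calE_m$.
Since $\ell_N\leq N\lambda$, the inequality \eqref{eq: key} gives $\mu_{\max}(\calE_m)=\mu_{\min}(\calG)\leq m\lambda$.
Therefore $\calE_m$ is semistable of slope $m\lambda$ for all $m\gg0$.

Some positive multiple of $\lambda$ is then the degree of a line bundle, namely of $\det\calE_m$.
So condition (1) of Theorem \ref{thm: criterion} holds for a sufficiently divisible power of $\calL$.
Condition (2) follows from \eqref{eq: surjections}.
\end{proof}

\subsection{Morphisms onto a $K$-trivial base}

\begin{cor}\label{cor: wild in text}
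Let $f:X\rightarrow Y$ be a surjective morphism of smooth projective varieties.
Assume that $-K_X$ is nef, that $K_Y\equiv0$, and that $Y$ is not uniruled.
Then over a big open subset of $Y$, the morphism $f$ is the bundle associated to a torsor under an affine group scheme of finite type.
\end{cor}
\begin{proof}
We may assume $\dim Y>0$.
Take $B=Y$.
Let $B^\circ$ be a big open subset over which $f$ is flat, and let $R$ be the graph of $f$ over $B^\circ$.
Settings \ref{set: family} holds with $\calN=\calO_B$.
Let $\calL$ and $S$ be given by Proposition \ref{prop: direct images} and Theorem \ref{thm: criterion}.
Shrink $B^\circ$ to a big open subset on which $f_*\calL$ is locally free.
Over each point of codimension at most one, the geometric fibre of $R\subset\bbP(f_*\calL)$ is projectively equivalent to $\Proj S$.
We conclude by Lemma \ref{lem: Hilbert}.
\end{proof}

\section{Splitting of maps to non-uniruled varieties}\label{section: splitting}
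We now prove Theorem \ref{thm: splitting}.
Replacing $k(Y)$ by its algebraic closure in $k(X)$ keeps $Y$ non-uniruled.
After this, the cases $\dim Y=0$ and $\dim Y=\dim X$ are trivial.
So we may work in the following situation.

\begin{set}\label{set: map}
Let $X$ be a smooth projective non-uniruled variety of dimension $n$ with $K_X\equiv0$.
Let $f:X\dashrightarrow Y$ be a dominant map to a non-uniruled variety such that $0<\dim Y<n$ and $k(Y)$ is algebraically closed in $k(X)$.
\end{set}

\subsection{Flat models}
A \textbf{flat model} of $f$ is a faithfully flat morphism $U\rightarrow V$ representing $f$, whose generic fibre is projective.
Here $U$ is a big open subset of $X$, and $V$ is a smooth open subset of a normal projective model of $Y$.
We denote it again by $f$.

\begin{lem}\label{lem: model}
A flat model exists.
\end{lem}
\begin{proof}
By flattening (\cite{RG71}), we may take $Y$ to be a normal projective variety over which the graph of $f$ in $X\times Y$ is flat.
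Then $f$ is flat on its domain of definition $X^\circ$, which is big.
Let $U\subset X^\circ$ be the preimage of the smooth locus of $Y$.
By flatness, $U$ is big and $V=f(U)$ is open.

Let $\Gamma$ be the normalization of the graph.
As $X$ is smooth, every component $E$ of the exceptional locus of $\Gamma\rightarrow X$ is a divisor and is birationally ruled over its image in $X$ (\cite[Theorem VI.1.2 \& Theorem VI.1.5]{Kol96}).
The map $\Gamma\rightarrow X\times Y$ is finite, so the rational curves of this ruling are not contracted in $Y$.
Since $Y$ is not uniruled, $E$ does not dominate $Y$.
Hence $U\rightarrow V$ and $\Gamma\rightarrow Y$ have the same generic fibre, and it is projective.
\end{proof}

\begin{lem}\label{lem: tame}
Let $f:U\rightarrow V$ be a flat model with generic fibre $U_\xi$.
Then
\begin{enumerate}
\item the geometric generic fibre $U_{\bar\xi}$ is integral, normal and not uniruled, and
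\item the line bundle on $X$ that extends $f^*\omega_V$ is numerically trivial.
\end{enumerate}
\end{lem}
\begin{proof}
The variety $U_\xi$ is regular and geometrically irreducible, and its canonical divisor is numerically trivial.
The normalization $U'$ of $(U_{\bar\xi})_{\mathrm{red}}$ is not uniruled, since $X$ is not.
If $U_{\bar\xi}$ were not normal, then by Theorem \ref{thm: Tanaka} the divisor $K_{U'}$ would have negative degree on general complete intersection curves.
This contradicts Theorem \ref{thm: MM}, and proves (1).

Let $D$ be a divisor on $X$ representing $f^*\omega_V$, and let $H$ be ample on $X$.
General complete intersection curves for a large multiple of $H$ lie in $U$, and their images cover a dense subset of $V$.
So $D\cdot H^{n-1}\geq0$ by Theorem \ref{thm: MM}.
On the other hand, $f$ is separable by (1), so $f^*\Omega_V\rightarrow\Omega_U$ is injective.
Proposition \ref{prop: semistability} then gives $D\cdot H^{n-1}\leq0$.
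Thus $D\cdot H^{n-1}=0$ for every ample $H$.
Varying $H$ in the direction of $D$, we also get $D^2\cdot H^{n-2}=0$.
By the Hodge index theorem, $D\equiv0$.
\end{proof}

\begin{prop}\label{prop: bundle}
There is a flat model $f:U\rightarrow V$ together with
\begin{enumerate}
\item a normal projective variety $W\subset\bbP^d$ whose stabilizer $G\subset\PGL_{d+1}$ is a finite group scheme,
\item a vector bundle $\calA$ on $V$ and a closed subscheme $\calX\subset\bbP(\calA)$, obtained from $W\subset\bbP^d$ by twisting with a $G$-torsor $P\rightarrow V$, and
\item an open immersion $U\hookrightarrow\calX$ over $V$, such that $\calO_{\calX}(1)|_U$ extends to an ample line bundle $\calL$ on $X$.
\end{enumerate}
\end{prop}
\begin{proof}
Start with any flat model.
We verify Settings \ref{set: family} for
\[
B=X,\qquad B^\circ=U,\qquad R=U\times_VU\subset U\times X.
\]
The morphism $f$ is flat between smooth varieties, so it is a local complete intersection morphism.
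Hence $R$ is Gorenstein, and $\omega_R\cong g^*\omega_{U/V}\otimes h^*\omega_X$.
The line bundle $\omega_{U/V}$ has degree zero by Lemma \ref{lem: tame}.
The generic fibre of $g$ is $R_\eta=U_\xi\otimes_{k(V)}k(X)$, which is projective and integral.
It is regular because $U_\xi$ is regular and $k(X)$ is a finitely generated separable extension of $k(V)$.
Since $g$ is flat, $R$ is integral.

It remains to check coherence.
Let $\mathcal I$ be the ideal of the diagonal section of $g$, and let $\calM$ be a line bundle on $X$.
The space $H^0(R_\eta,h^*\calM)$ has finite dimension.
So for $c\gg0$, the map
\[
g_*h^*\calM\longrightarrow g_*(h^*\calM/\mathcal I^ch^*\calM)
\]
is injective at $\eta$.
Its source is torsion-free, so it is injective.
Its target is coherent, as the thickened diagonal is finite over $U$.
Thus $g_*h^*\calM$ is coherent.

Let $\calL$ and $S$ be given by Proposition \ref{prop: direct images} and Theorem \ref{thm: criterion}, and put $W=\Proj S\subset\bbP(S_1)=\bbP^d$.
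Let $\calA_m=f_*(\calL^m|_U)$ and $\calA=\calA_1$.
By flat base change we have $f^*\calA_m=\calE_m$, so $\calA_m$ is coherent by faithfully flat descent.
Removing a subset of codimension two from $V$, and its preimage from $U$, we may assume that $\calA$ is locally free.
As $\calL$ is very ample on $X$, the map $U\rightarrow\bbP(\calA)$ is an immersion.
Let $\calX$ be the closure of its image, so that $U$ is open in $\calX$.
Shrinking once more in codimension two, we may assume that $\calX$ is flat over $V$.

Let $x\in U$ be a point of codimension at most one, and put $v=f(x)$.
The map $\calO_{V,v}\rightarrow\calO_{U,x}$ is faithfully flat.
So by Theorem \ref{thm: criterion}, the algebra $\calO_{V,v}\oplus\bigoplus_{m\geq1}\calA_{m,v}$ is generated in degree one.
Its $\Proj$ equals $\calX\times_V\Spec\calO_{V,v}$, because both are integral closed subschemes of the same projective space with the same generic fibre.
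By the same theorem, the geometric fibre of $\calX$ over $v$ is projectively equivalent to $W$.
Hence the open subset $V^\circ$ of Lemma \ref{lem: Hilbert} has big preimage in $X$.
We replace $V$ by $V^\circ$ and $U$ by its preimage.
This gives (2) and (3).

By Lemma \ref{lem: tame}, $W$ is a normal non-uniruled variety.
It spans $\bbP^d$, as the embedding of $U_\xi$ is given by a complete linear system.
If $G$ were not finite, then $G_{\mathrm{red}}$ would contain a copy of $\bbG_a$ or $\bbG_m$.
Only the identity of $\PGL_{d+1}(k)$ fixes every point of an irreducible variety that spans $\bbP^d$.
So this subgroup would act non-trivially on $W$, and $W$ would be uniruled.
This proves (1).
\end{proof}

\subsection{The product structure}

\begin{thm}\label{thm: splitting in text}
Under Settings \ref{set: map}, there are a finite \'etale cover $X'\rightarrow X$ and a finite universal homeomorphism $W\times Z\rightarrow X'$ such that
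\begin{enumerate}
\item $W$ and $Z$ are normal projective varieties with numerically trivial $\bbQ$-Cartier canonical divisors, and
\item the induced map $W\times Z\dashrightarrow Y$ is the projection to $Z$ followed by a generically finite map.
\end{enumerate}
\end{thm}
\begin{proof}
We use the data of Proposition \ref{prop: bundle}, and first trivialize the torsor.
The identity component $G^0$ is infinitesimal.
A connected component $V_1$ of $P/G^0$ is finite \'etale over $V$, and the part of $P$ above $V_1$ is a finite universal homeomorphism onto $V_1$.
So for some power $q$ of $p$, the Frobenius $V_2:=V_1^{(1/q)}\rightarrow V_1$ lifts to $P$.
Therefore
\[
\calX\times_VV_2\cong W\times V_2,
\]
and $\calO_\calX(1)$ pulls back to $\calO_W(1)\boxtimes\calM$ for a line bundle $\calM$ on $V_2$.

Put $U_i=U\times_VV_i$.
Then $U_2$ is an open subset of the normal variety $W\times V_2$.
It contains the generic fibre over $V_2$ and meets every fibre.
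Since $W$ is irreducible, $U_2$ is big in $W\times V_2$.
The map $U_2\rightarrow U_1$ is a finite universal homeomorphism, so $U_1$ is a connected finite \'etale cover of $U$.
By purity of the branch locus, it extends to a finite \'etale cover $X'\rightarrow X$.
Let $\widetilde X$ be the normalization of $X'$ in $k(U_2)$.
Then $\widetilde X\rightarrow X'$ is a finite universal homeomorphism, and $U_2$ is a big open subset of $\widetilde X$ as well.

Let $\widetilde\calL$ be the pullback of $\calL$ to $\widetilde X$, which is ample.
Restricting to the common big open subset $U_2$, we obtain an isomorphism of graded rings
\begin{equation}\label{eq: Segre}
\bigoplus_{m\geq0}H^0(\widetilde X,\widetilde\calL^m)\cong\bigoplus_{m\geq0}H^0(W,\calO_W(m))\otimes_kH^0(V_2,\calM^m).
\end{equation}
The left hand side is finitely generated.
Evaluation at a closed point of $W$ maps it onto the ring $T=\bigoplus_mH^0(V_2,\calM^m)$.
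So $T$ is finitely generated with $T_0=k$, and $Z=\Proj T$ is a projective variety.
The right hand side of \eqref{eq: Segre} is a Segre product, so taking $\Proj$ gives
\[
\widetilde X\cong W\times Z.
\]
In particular, $Z$ is normal.
On $U_2$, this isomorphism is the product of the identity of $W$ and the natural map $V_2\dashrightarrow Z$.
That map is therefore birational, which proves (2).

Finally, $\omega_{U_2}$ is the tensor product of the pullbacks of $\omega_{U/V}$ and $\omega_{V_2}$, and $\omega_{V_2}^q$ is the pullback of $\omega_V$.
By Lemma \ref{lem: tame}, the divisor $qK_{\widetilde X}$ is linearly equivalent to the pullback of a numerically trivial divisor on $X$.
We restrict it to the slices of $W\times Z$ through a smooth point.
This shows that $qK_W$ and $qK_Z$ are Cartier and numerically trivial, which proves (1).
\end{proof}

\section{Decomposition into primitive factors}\label{section: decomposition}
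In this section we prove Theorem \ref{thm: decomposition}.
The factors in Theorem \ref{thm: splitting} may be singular, so we cannot apply that theorem to them.
We apply it again to an \'etale cover of $X$ and compare the two products.
Throughout, $X$ is a smooth projective non-uniruled variety of positive dimension with $K_X\equiv0$.

\subsection{Existence of the decomposition}

\begin{lem}\label{lem: factors}
Let $X\rightarrow X_1\times\cdots\times X_r$ be a finite universal homeomorphism, where the $X_i$ are normal projective varieties of positive dimension.
Then each $X_i$ is $\bbQ$-factorial and not uniruled, and its finite quasi-\'etale covers are \'etale.
If $X\rightarrow X_i$ is a fibration, then $K_{X_i}\equiv0$.
\end{lem}
\begin{proof}
A uniruled factor would make $X$ uniruled.
Given a prime divisor on the product, its reduced preimage in $X$ is Cartier.
The norm of that preimage is a Cartier multiple of the given divisor.
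So the product is $\bbQ$-factorial, and restricting to a slice shows that $X_i$ is too.

A finite \'etale cover of a big open subset of $X_i$ pulls back to one of a big open subset of $X$, which extends over $X$ by purity.
This extension descends to the product.
Its restriction to a slice extends the given cover over $X_i$.

For the last statement we may assume $r\geq2$.
The fibration $X\rightarrow X_i$ is equidimensional, so it is a flat model over the smooth locus of $X_i$.
By Lemma \ref{lem: tame}, the pullback of $K_{X_i}$ is numerically trivial, and hence so is $K_{X_i}$.
\end{proof}

\begin{lem}\label{lem: refinement}
Let $V,T,W,Z$ be normal projective varieties, and let $M\rightarrow V\times T$ be a finite \'etale cover with $M\approx W\times Z$.
Assume that the projection to $Z$ contracts the connected components of the general fibre of $M\rightarrow V$.
Then $V$ has a finite \'etale cover $V'$ with $V'\approx W'\times Z$ for a normal projective variety $W'$.
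\end{lem}
\begin{proof}
The map $M\rightarrow V$ is proper and flat with geometrically reduced fibres.
So in its Stein factorization $M\rightarrow V'\rightarrow V$, the second map is finite \'etale (\cite[X.1.2]{SGA1}).
For some $q$, we get a surjective morphism $u:W\times Z\rightarrow V'^{(q)}$ whose fibres are connected of dimension $\dim T$.
The projection to $Z$ contracts the general fibre of $u$.
By the rigidity lemma (\cite[Lemma 1.6]{KM98}), it contracts every fibre.

Let $H$ be ample on $V'^{(q)}$.
For a curve $C\subset W$, the degree of $u^*H$ on $C\times\{z\}$ does not depend on $z\in Z$.
So all the maps $u(-,z)$ contract the same curves.
Let $W\rightarrow W'$ be the fibration in the Stein factorization of one of them.
Then $u$ contracts the fibres of $W\times Z\rightarrow W'\times Z$, and so it factors through a surjective morphism $u':W'\times Z\rightarrow V'^{(q)}$.
Each fibre of $u'$ is connected and lies in a slice $W'\times\{z\}$, on which $u'$ contracts no curve.
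Hence $u'$ is bijective.
\end{proof}

\begin{thm}\label{thm: decomposition in text}
There are a finite \'etale cover $X'\rightarrow X$, with Albanese morphism $a:X'\rightarrow A$, and fibrations $X'\rightarrow X_i$ onto $\bbQ$-factorial primitive varieties with $\widehat q(X_i)=0$, such that
\[
X'\longrightarrow A\times X_1\times\cdots\times X_r
\]
is a finite universal homeomorphism.
\end{thm}
\begin{proof}
Say that a normal projective variety $V$ has property (P) if no finite \'etale cover of $V$ has a dominant rational map to a non-uniruled variety $Y$ with $0<\dim Y<\dim V$.
This property is invariant under $\approx$ and passes to finite \'etale covers.

Consider all finite \'etale covers $X'\rightarrow X$ with $X'\approx V_1\times\cdots\times V_s$, where the $V_i$ are normal projective varieties of positive dimension.
We always have $s\leq\dim X$, and we choose one with $s$ maximal.
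Note that we may replace any $V_i$ by a finite \'etale cover, if we change $X'$ accordingly.

We claim that every $V_i$ has property (P).
Otherwise, after such a replacement and a renumbering, there is a dominant map $V_1\dashrightarrow Y$ with $Y$ non-uniruled and $0<\dim Y<\dim V_1$.
After twisting by Frobenius, we may assume that $X'\rightarrow\prod V_i$ is a morphism.
We apply Theorem \ref{thm: splitting} to $X'\rightarrow V_1\dashrightarrow Y$.
This gives a finite \'etale cover of $X'$, and so a finite \'etale cover $M$ of $\prod V_i$, with $M\approx W\times Z$ and $Z$ generically finite over $Y$.
The assumption of Lemma \ref{lem: refinement} holds with $V=V_1$ and $T=\prod_{i\geq2}V_i$.
So a finite \'etale cover of $V_1$ is $\approx W'\times Z$.
Both factors have positive dimension, as $\dim Z=\dim Y$.
This contradicts the maximality of $s$ and proves the claim.

It remains to collect the abelian factors.
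Passing to finite \'etale covers, we may assume that each $V_i$ either has $\widehat q(V_i)=0$ or has a non-constant morphism to an abelian variety.
Say that the first case occurs exactly for $i\leq r$, and put $V_0=\prod_{i>r}V_i$.
Subvarieties of abelian varieties are not uniruled.
So by (P), there is a morphism from $V_0$ to an abelian variety $A'$ which is generically finite onto its image.

Assume again that $X'\rightarrow\prod V_i$ is a morphism, and put $d=\dim X-\dim V_0$.
The fibres of $X'\rightarrow V_0$ are universally homeomorphic to $V_1\times\cdots\times V_r$, so $a$ contracts them.
Conversely, $X'\rightarrow V_0\rightarrow A'$ factors through $a$.
Hence the general fibre of $a$ has dimension $d$.
By Theorem \ref{thm: FZ}, the map $a$ is surjective and all of its fibres are connected of dimension $d$.
Each of them is a disjoint union of $d$-dimensional fibres of $X'\rightarrow V_0$, and so it is a single one.
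Therefore $X'\rightarrow A\times V_1\times\cdots\times V_r$ is bijective.

For $i\leq r$, let $X'\rightarrow X_i\rightarrow V_i$ be the Stein factorization.
The map $X_i\rightarrow V_i$ is bijective, so $X_i$ has property (P) and $\widehat q(X_i)=0$.
By Lemma \ref{lem: factors}, it is $\bbQ$-factorial and primitive.
\end{proof}

\subsection{Non-uniruled images and uniqueness}

\begin{thm}\label{thm: images in text}
Let $X'\rightarrow A\times X_1\times\cdots\times X_r$ be as in Theorem \ref{thm: decomposition in text}, and let $X'\dashrightarrow Y$ be a dominant map to a non-uniruled variety.
Then there are an abelian subvariety $A_0\subset A$ and a subset $J\subset\{1,\dots,r\}$ such that $k(Y)$ and $k(A/A_0\times\prod_{i\in J}X_i)$ have the same algebraic closure in $k(X')$.
In particular, the subfields $k(X_i)\subset k(X')$ depend only on $X'$, up to order.
\end{thm}
\begin{proof}
By Theorem \ref{thm: splitting}, some finite \'etale cover of $X'$ is $\approx W\times Z$, with $Z$ generically finite over $Y$.
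A finite \'etale cover of a product of projective varieties is dominated by a product of finite \'etale covers (\cite[X.1.7]{SGA1}).
So there are an \'etale isogeny $A'\rightarrow A$, finite \'etale covers $X_i'\rightarrow X_i$, and a surjective morphism
\[
u:A'\times X_1'\times\cdots\times X_r'\longrightarrow Z^{(q)}
\]
for some $q$, which represents the projection to $Z$.

Since $\widehat q(X_i)=0$, the Picard scheme of $X_i'$ has dimension zero.
By the seesaw theorem, the pullback of a very ample line bundle under $u$ has the form $\calM_0\boxtimes\calM_1\boxtimes\cdots\boxtimes\calM_r$.
Each $\calM_i$ is globally generated.
So $\calM_0$ defines a quotient $A'\rightarrow A'/A_0'$ by an abelian subvariety, and $\calM_i$ defines a fibration $X_i'\rightarrow Z_i$ for $i\geq1$.
The Stein factorization of $u$ is the product of these maps, followed by a finite surjection
\[
A'/A_0'\times Z_1\times\cdots\times Z_r\longrightarrow Z^{(q)}.
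\]
As $Z$ is not uniruled, no $Z_i$ is uniruled.
Since $X_i$ is primitive, either $Z_i$ is a point or $X_i'\rightarrow Z_i$ is birational.
Let $J$ be the set of indices of the second kind, and let $A_0$ be the image of $A_0'$.
Then, inside an algebraic closure of $k(X')$, the fields
\[
k(Y),\qquad k(Z),\qquad k\Big(A'/A_0'\times\prod_iZ_i\Big),\qquad k\Big(A/A_0\times\prod_{i\in J}X_i\Big)
\]
all have the same algebraic closure.
This proves the first statement.

Now consider the subfields $k\subsetneq l\subset k(X')$ that are algebraically closed in $k(X')$ and have a non-uniruled model.
By the first statement, the $k(X_i)$ are exactly the minimal ones that are not contained in $k(A)$.
This description depends only on $X'$.
\end{proof}

\end{document}
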